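\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newcommand{\e}{\varepsilon}
\newcommand{\Merge}{\mathrm{Merge}}
\newcommand{\Split}{\mathrm{Split}}
\newcommand{\F}{\mathcal F}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\title{A Sublinear Upper Bound on the Bers Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Every closed hyperbolic surface of genus $g$ can be cut into pairs of pants along geodesics whose lengths are bounded in terms of $g$ alone. The best such bound is the Bers constant $B_g$. Buser conjectured that it grows like $\sqrt g$, yet the known upper bounds are linear in $g$. We prove that $B_g=O(g^{4/5}\log^{8/5}g)$. This settles the question of whether $B_g$ is sublinear, although it does not reach Buser's exponent. The same bound holds for triangulated surfaces, with $g$ replaced by the number of triangles. The proof sweeps the surface with curves, and it resembles the analysis of the Mapper in grouping critical points according to a coarse cover. Many saddles carried by two elements of the cover can be passed together, at a cost that depends only on the size of these elements. The curves then need to be shortened only a bounded number of times per group.
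\end{abstract}

\section{Introduction}

A closed hyperbolic surface of genus $g\ge2$ can be cut into pairs of pants along $3g-3$ disjoint simple closed geodesics. Many constructions start from such a decomposition, for instance the Fenchel--Nielsen coordinates, and it often matters that the geodesics be short. Bers~\cite{Bers} proved that they can be chosen with lengths bounded by a function of $g$. The smallest such function is the \emph{Bers constant} $B_g$.

Its order of growth is unknown. Buser showed that $B_g\ge\sqrt{6g}-2$ and conjectured that $B_g=O(\sqrt g)$~\cite[Chapter~5]{Buser}. Buser and Sepp\"al\"a~\cite{BS} gave a linear upper bound in 1992. Later work has lowered the multiplicative constant, down to Parlier's bound $B_g\le4\pi(g-1)$~\cite{Parlier}. To our knowledge, no bound of the form $o(g)$ has been proved.

The linear bounds can be viewed as sweeps. The curves are components of level sets of a function, the pants surround its saddles, and the way they fit together is recorded by its Reeb graph. A level set has total length $O(g)$, and the difficulty is that this length may concentrate in one component. It is natural to cut such a component in two along a shortcut whenever it appears. This plan meets two obstacles:
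\begin{itemize}
\item The number of repairs. There are about $g$ saddles, and each of them may join two long curves. Every shortcut adds length and damages the part of the surface that remains to be swept.
\item The supply of shortcuts. By the time a long curve appears, the sweep may have destroyed all short paths between distant points of that curve.
\end{itemize}

The \emph{Mapper}~\cite{SMC} is a coarse version of the Reeb graph, built from the nerve of a cover. Carri\`ere and Oudot~\cite{CO} identified what this coarsening forgets. The critical values within a piece of the cover can be merged into a single event. The holes carried by two adjacent elements, which appear as parallel edges of the multinerve, vanish in the nerve. In both cases the error is controlled by the granularity of the cover, \emph{however many} features are involved. Can a sweep pass its saddles in bundles in the same way? Can it keep enough shortcuts while retaining only part of a nerve? We show that both are possible.

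\paragraph{Contributions.} We prove that
\[
B_g=O\big(g^{4/5}\log^{8/5}g\big)
\]
(Theorem~\ref{th:bers}). Buser's conjecture itself remains open. In more detail:
\begin{itemize}
\item We describe sweeps by two operators on ribbon graphs. A Merge passes all the saddles in a bundle, and a Split shortens a curve (Section~\ref{sec:sweeps}).
\item We show that a graph of bounded degree, once a small separator is removed, falls into small parts and parts with a \emph{cube cover}. This is a partition into small connected cells whose nerve contains a spanning hypercube (Theorem~\ref{th:structure}). The hypercube is our supply of shortcuts.
\item We sweep a part with a cube cover by gathering the current curves into $N$ groups. Some pair of groups carries a fraction $1/N^2$ of the remaining saddles, and one Merge passes them all. The number of repairs is therefore about $N^2$, up to a logarithm, instead of $g$ (Proposition~\ref{prop:part}).
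\item The argument is combinatorial, so it also applies to triangulated surfaces (Corollary~\ref{cor:discrete}).
\end{itemize}

\paragraph{Related work.} Square-root bounds are known for punctured spheres and hyperelliptic surfaces, and in terms of the number of punctures when the genus is fixed~\cite{BSab,BP,BPS}. Chambers~\cite{Chambers} found pants decompositions whose curves have \emph{diameter} $O(\sqrt g)$, which does not bound their lengths. Guth, Parlier and Young~\cite{GPY} showed that, for every $\delta>0$, random surfaces of large genus need total length at least $g^{7/6-\delta}$. For surfaces glued from $t$ triangles, Colin de Verdi\`ere, Hubard and de Mesmay~\cite{CHM} obtained curves of length $O(\sqrt{gt})$, which is linear when $g$ is proportional to $t$.

From~\cite{CO} we take the names of our operators, and our bundling of saddles resembles the principle described above; no theorem of that paper is needed. Our construction of cube covers adapts the greedy arguments that produce either a minor or a separator~\cite{AST,PRS,KR}, and combines them with the confluent flow theorem of Chen et al.~\cite{Confluent}. The routes in the hypercube are those of Valiant and Brebner~\cite{VB}. The majority argument that makes them tolerate failures is in the spirit of Dwork et al.~\cite{DPPU}.

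\section{Background}

All surfaces are oriented, all implied constants are absolute, and $\log$ is the natural logarithm. Graphs are finite and may have loops and multiple edges. A set of vertices is \emph{connected} if it induces a connected subgraph.

\subsection{Pants Decompositions}

A \emph{pants decomposition} of a closed surface of genus $g\ge2$ is a maximal family of disjoint, non-contractible, pairwise non-isotopic simple closed curves. On a hyperbolic surface, replacing each curve by the geodesic in its free homotopy class gives a pants decomposition again and does not increase lengths.

We call a finite family of disjoint simple closed curves \emph{complete} if it cuts the surface into discs, annuli and pairs of pants.

\begin{lemma}\label{lem:complete}
A complete family on a closed surface of genus at least $2$ contains a pants decomposition.
\end{lemma}
\begin{proof}
Keep one curve from each non-contractible isotopy class that occurs in the family. Let $c$ be a non-contractible simple closed curve disjoint from the kept curves. Its geometric intersection number with every curve of the family is zero, so it can be isotoped off the whole family. It then lies in a disc, an annulus or a pair of pants, and is isotopic to a boundary curve of that piece. Hence the kept curves form a maximal family.
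\end{proof}

\subsection{Ribbon Graphs}

A \emph{ribbon graph} is a graph $G$ together with an oriented surface $\Sigma(G)$ made of one disc per vertex and one band per edge. A graph embedded in a surface is a ribbon graph, with $\Sigma(G)$ a regular neighborhood.

The boundary circles of $\Sigma(G)$ are its \emph{faces}. A face runs alternately along \emph{sides} of bands and along \emph{corners}, which are arcs on the boundaries of the discs. Its \emph{length} is its number of sides, and it traces a closed walk of that length in $G$. Each edge has two sides, and a vertex of degree $k\ge1$ has $k$ corners.

We use the following consequence of Buser's triangulation by trigons. The annuli in the statement surround the short geodesics.

\begin{theorem}[Theorem 4.5.2 in~\cite{Buser}]\label{th:trigons}
Every closed hyperbolic surface $S$ of genus $g$ contains an embedded graph $G$ with $O(g)$ edges, each of length $O(1)$, such that every face of $G$ has length at most $3$ and every component of $S\setminus\Sigma(G)$ is a disc or an annulus.
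\end{theorem}

A routine construction, given in Appendix~\ref{app:degree}, bounds the degrees.

\begin{lemma}\label{lem:degree}
Let $G$ be a ribbon graph with $m$ edges, no isolated vertex, and faces of length at most $3$. There is a graph $G'$ embedded in $\Sigma(G)$, with $2m$ vertices, degrees at most $9$ and faces of length at most $3$, such that:
\begin{itemize}
\item[\rm(i)] every component of $\Sigma(G)\setminus\Sigma(G')$ is a disc or an annulus;
\item[\rm(ii)] every closed walk in $G'$ is freely homotopic in $\Sigma(G)$ to a closed walk in $G$ with no more edges.
\end{itemize}
\end{lemma}

\subsection{Confluent Flows}

\begin{theorem}[Chen et al.~\cite{Confluent}]\label{th:confluent}
Consider a directed graph with $k$ sinks and nonnegative demands at its nodes. Suppose that a flow routes all demands to the sinks, and that at every node the incoming flow plus the demand is at most $\kappa$. Then the demands can be routed along disjoint trees directed towards the sinks, each carrying total demand at most $\kappa(1+\log k)$.
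\end{theorem}

We need it in the following form. For vertex sets $A\subseteq U$, let $\partial A$ be the set of vertices of $U\setminus A$ that have a neighbor in $A$.

\begin{corollary}\label{cor:forest}
Let $U,Y_1,\dots,Y_k$ be disjoint vertex sets in a graph, with each $Y_i$ connected. For $A\subseteq U$, let $k(A)$ be the number of sets $Y_i$ that have a neighbor in $A$. Suppose that
\[
|A|\le\kappa\big(|\partial A|+k(A)\big)\quad\text{for all }A\subseteq U.
\]
Then $U$ can be partitioned into possibly empty sets $U_1,\dots,U_k$ of size at most $(\kappa+1)(1+\log k)$, with each $U_i\cup Y_i$ connected.
\end{corollary}
\begin{proof}
Contract each $Y_i$ to a sink. Direct the edges within $U$ both ways, and the edges from $U$ to a sink towards the sink. Join a source to every vertex of $U$ by an arc of capacity $1$. Give capacity $\kappa+1$ to every vertex of $U$ and every sink.

A finite cut consists of some source arcs and a set $D$ of nodes. Let $A$ be the set of vertices of $U\setminus D$ that cannot reach a sink by a path avoiding $D$. Then $D$ contains $\partial A$ and all sinks adjacent to $A$, so $|A|\le\kappa|D|$. The source arc of every vertex of $U\setminus(A\cup D)$ belongs to the cut. So the cut has capacity at least
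\[
|U|-|A|-|D|+(\kappa+1)|D|\ge|U|.
\]
By the max-flow min-cut theorem, unit demands on $U$ can be routed within the capacities. Apply Theorem~\ref{th:confluent}.
\end{proof}

\section{Sweeps}\label{sec:sweeps}

In this section we turn the search for short pants decompositions into a problem on ribbon graphs. The surface $\Sigma(G)$ is the part that remains to be swept, and its faces are the current level curves. Passing a saddle amounts to cutting $\Sigma(G)$ along an arc with endpoints on the boundary.

\subsection{Operators on Ribbon Graphs}

\paragraph{Merge.} Deleting an edge cuts across its band. If the two sides of the edge lie on different faces, these faces are joined. Otherwise their common face is divided in two. In both cases the total length of the faces involved drops by $2$, and no other face changes.

\begin{definition}[Merge]
Given a set $E$ of edges of $G$, the ribbon graph $\Merge_E(G)$ is obtained by deleting the edges of $E$ one at a time.
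\end{definition}

Induction on the number of deletions gives the following bound, which does not depend on the size of $E$.

\begin{lemma}\label{lem:merge}
Let $\F$ be a set of faces of total length at most $L$ that contains both sides of every edge of $E$. At every stage of $\Merge_E$, the faces outside $\F$ are unchanged, and the faces that replace those of $\F$ have total length at most $L$.
\end{lemma}

\paragraph{Split.} The second operator cuts along a path instead of across an edge.

\begin{definition}[Split]
Let $p,q$ be distinct corners of one face. Let $P$ be a simple path between their vertices, with $|P|\ge0$ edges. The ribbon graph $\Split_{p,q,P}(G)$ is obtained by cutting $\Sigma(G)$ along an embedded arc from $p$ to $q$ that follows $P$ through its discs and bands.
\end{definition}

Every vertex and every edge of $P$ is replaced by two copies. All other edges are kept, and an end at a vertex of $P$ goes to one of its copies. Since the surface is oriented, we have:

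\begin{lemma}\label{lem:split}
Suppose that $p$ and $q$ divide their face into arcs of lengths $\ell_1$ and $\ell_2$. Then $\Split_{p,q,P}$ replaces this face by two faces, of lengths $\ell_1+|P|$ and $\ell_2+|P|$. Each consists of one of the arcs and a copy of $P$. The other faces are unchanged as boundary circles, and keep their lengths.
\end{lemma}

\subsection{Connection to Pants Decompositions}

\begin{definition}
A \emph{sweep} of $G$ is a sequence $G=G_0,G_1,\dots,G_k$, where $G_k$ has no edges and each $G_{i+1}$ is obtained from $G_i$ by one deletion or one Split. The \emph{width} $w(G)$ is the least $L$ such that, in some sweep, all faces of all $G_i$ have length at most $L$.
\end{definition}

\begin{proposition}\label{prop:pants}
The surface $\Sigma(G)$ has a complete family that includes its boundary circles, in which every curve is freely homotopic to a closed walk in $G$ with at most $w(G)$ edges.
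\end{proposition}
\begin{proof}
Take an optimal sweep. Step $i$ cuts $\Sigma(G_i)$ along an arc. Remove from $\Sigma(G_i)$ an open regular neighborhood of the union of this arc and the whole boundary. What is left is a copy of $\Sigma(G_{i+1})$ in the interior of $\Sigma(G_i)$. What is removed consists of one pair of pants and some annuli. Since $\Sigma(G_k)$ is a union of discs, the boundary circles of these nested surfaces form a complete family.

Sending copies of vertices and edges to their originals defines a graph map $G_i\to G$. Up to homotopy, it agrees with the inclusion $\Sigma(G_i)\subseteq\Sigma(G)$. It sends each face of $G_i$ to a closed walk of the same length.
\end{proof}

\section{Cube Covers}\label{sec:covers}

In this section we set aside the paths that will serve as shortcuts. Only the underlying graph matters here. We fix a graph with $n$ vertices and degrees at most $9$, and we put
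\begin{equation}\label{eq:parameters}
\e=\Big(\frac{\log^3n}{n}\Big)^{1/5},\qquad \Lambda=\e n\log n=n^{4/5}\log^{8/5}n,
\end{equation}
\[
\rho=\Big\lceil\frac{2\log n}{\e}\Big\rceil,\qquad b=2\rho\lceil\log_2n\rceil,\qquad M=b+\Big(\frac{2b}{\e}+1\Big)(1+\log n).
\]
Thus $b=O(\e^{-1}\log^2n)$ and $M=O(\e^{-2}\log^3n)$. We assume that $n$ exceeds an absolute constant, so that
\begin{equation}\label{eq:large}
\e\le\tfrac1{16},\qquad \e b\ge1,\qquad b\le\e\Lambda,\qquad (2\log_2n+1)M\le\Lambda/20 .
\end{equation}
Two points of $\{0,1\}^d$ are \emph{adjacent} if they differ in exactly one coordinate.

\begin{definition}
A \emph{cube cover} of a vertex set $K$ is a partition of $K$ into connected \emph{cells} $C_x$, $x\in\{0,1\}^d$, with connected \emph{cores} $Y_x\subseteq C_x$, such that:
\begin{itemize}
\item[\rm(i)] some edge joins $Y_x$ to $Y_y$ whenever $x$ and $y$ are adjacent;
\item[\rm(ii)] $|Y_x|=b$ and $|C_x|\le M$ for all $x$, and $2^db\le2\e|K|$.
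\end{itemize}
\end{definition}

Note that $d\le\log_2n\le b$. The main result of this section is the following.

\begin{theorem}\label{th:structure}
The vertex set has a partition $Z\sqcup K_1\sqcup\dots\sqcup K_r$ such that $|Z|=O(\Lambda)$, no edge joins two different parts $K_i$, and every part with more than $\Lambda$ vertices has a cube cover.
\end{theorem}

It follows from repeated use of one step.

\begin{lemma}\label{lem:step}
Every set $V$ of $v>\Lambda$ vertices has a partition $Z'\sqcup V_1\sqcup V_2$ such that $|Z'|\le10\e v$, no edge joins $V_1$ to $V_2$, $|V_2|\le7v/9$, and either $|V_1|\le7v/9$ or $V_1$ has a cube cover.
\end{lemma}
\begin{proof}
Let $d$ be the largest integer with $2^db\le\e v$. By~\eqref{eq:large} we have $d\ge0$. We maintain a set $J\subseteq\{0,1\}^d$ and a partition of $V$ into $U$, $W$, $X$ and cores $Y_x$, $x\in J$, with three invariants:
\begin{itemize}
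\item[(a)] no edge joins $U$ to $W$;
\item[(b)] $|X|\le\e|W|$;
\item[(c)] each core is connected and has $b$ vertices, and cores with adjacent indices are joined by an edge.
\end{itemize}
Initially $U=V$ and the other sets are empty. We stop as soon as $|W|\ge v/4$. Until then,
\begin{equation}\label{eq:U}
|U|\ge v-\frac v4-\frac{\e v}{4}-\e v\ge\frac{2v}3 .
\end{equation}
For $A\subseteq U$, write $A^*=U\setminus(A\cup\partial A)$, and let $j(A)$ be the number of cores with no neighbor in $A$.

\smallskip\noindent\emph{Cutting.} Suppose that some $A\subseteq U$ satisfies $|A|\ge|U|/3$ and $|\partial A|<\e(|A^*|+b\,j(A))$. Move $\partial A$ to $X$. Move $A^*$ and the $j(A)$ cores with no neighbor in $A$ to $W$, and remove the indices of these cores from $J$. Now $U=A$. The invariants are preserved, and $W$ grows strictly.

\smallskip\noindent\emph{Adding a core.} If no cut is possible, then
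\begin{equation}\label{eq:nocut}
|\partial A|\ge\e\big(|A^*|+b\,j(A)\big)\quad\text{for all $A\subseteq U$ with }|A|\ge|U|/3 .
\end{equation}
Taking $A=U$ shows that every core has a neighbor in $U$.

Let $D_r$ be the ball of radius $r$ around some vertex, in the subgraph induced by $U$. If $|D_{r+1}|\le2|U|/3$, apply~\eqref{eq:nocut} to $A=U\setminus D_{r+1}$. Here $\partial A\subseteq D_{r+1}\setminus D_r$ and $A^*\supseteq D_r$, so $|D_{r+1}|\ge(1+\e)|D_r|$. Since $(1+\e)^\rho\ge n$, every ball of radius $\rho$ has more than $2|U|/3$ vertices. Any two such balls meet, so $U$ is connected and has diameter at most $2\rho$.

If $J\ne\{0,1\}^d$, pick $x\notin J$. For each of the at most $d$ indices $y\in J$ adjacent to $x$, choose a neighbor of $Y_y$ in $U$. Join the chosen vertices by shortest paths in $U$, starting from one of them. (If there are none, take a single vertex of $U$.) This gives a connected set of at most $b$ vertices. Enlarge it inside $U$ to a connected set $Y_x$ of exactly $b$ vertices, which is possible by~\eqref{eq:large} and~\eqref{eq:U}. Remove $Y_x$ from $U$ and add $x$ to $J$. The invariants are preserved.

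\smallskip\noindent\emph{The two outcomes.} Each cut increases $|W|$, and at most $2^d$ cores are added between consecutive cuts. So the process ends.

Suppose it ends with $|W|\ge v/4$. The last step was a cut, so $|U|\ge2v/9$ by~\eqref{eq:U}. Take $V_1=U$ and $V_2=W$, and let $Z'$ be the union of $X$ and the cores. Then $|Z'|\le2\e v$, $|V_1|\le3v/4$ and $|V_2|\le7v/9$.

Otherwise it ends with $|W|<v/4$, $J=\{0,1\}^d$ and~\eqref{eq:nocut}. Let $V_1$ be the union of $U$ and the cores. Let $Z'$ consist of $X$ and the neighbors of the cores in $W$, and let $V_2=W\setminus Z'$. Then $|Z'|\le\e v+9\e v$, $|V_2|<v/4$, and no edge joins $V_1$ to $V_2$.

To build the cells, we check the hypothesis of Corollary~\ref{cor:forest} with $\kappa=2b/\e$. Let $A\subseteq U$.
\begin{itemize}
\item If $|A|\ge|U|/3$, then~\eqref{eq:nocut} and $\e b\ge1$ give $|\partial A|\ge j(A)$. Hence
\[
|\partial A|+k(A)\ge2^d>\frac{\e v}{2b}\ge\frac{|A|}{\kappa}.
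\]
\item If $|A|<|U|/3$ and $|A^*|\ge|U|/3$, apply~\eqref{eq:nocut} to $A^*$. Since $\partial(A^*)\subseteq\partial A$ and $(A^*)^*\supseteq A$, we get $|\partial A|\ge\e|A|\ge|A|/\kappa$.
\item If both $A$ and $A^*$ have fewer than $|U|/3$ vertices, then $|\partial A|>|U|/3>|A|$.
\end{itemize}
The corollary distributes $U$ among the cores, giving connected cells of size at most $M$. Finally $2^db\le\e v\le2\e|V_1|$ by~\eqref{eq:U}. So $V_1$ has a cube cover.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:structure}]
Apply Lemma~\ref{lem:step} recursively, starting from the whole vertex set. Stop at sets that have at most $\Lambda$ vertices or have a cube cover; these are the parts $K_i$. Let $Z$ be the union of all the sets $Z'$. The recursion has depth $O(\log n)$, and the sets treated at any one depth are disjoint. Hence $|Z|=O(\e n\log n)=O(\Lambda)$.
\end{proof}

\section{Sweeping a Part with a Cube Cover}\label{sec:part}

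We keep the parameters of Section~\ref{sec:covers}. The next result removes almost all the edges of a part while keeping the faces short.

\begin{proposition}\label{prop:part}
Let $K$ be a set of vertices of a ribbon graph, with $\Lambda<|K|\le n$. Suppose that $K$ has a cube cover, that its vertices have degree at most $9$, and that every face with a corner in $K$ has length at most $3$. Then there is a sequence of deletions and Splits such that:
\begin{itemize}
\item[\rm(i)] faces with no corner in $K$ are unchanged, and edges with no end in $K$ are neither deleted nor copied;
\item[\rm(ii)] every face created has length at most $5\Lambda$;
\item[\rm(iii)] at the end, the number of edges with an end at a vertex of $K$, or at a copy of one, is
\[
O\Big(\e|K|+\frac{|K|^2\log^6n}{\e^2\Lambda^2}\Big).
\]
\end{itemize}
\end{proposition}

The proof occupies this section. It alternates \emph{rounds}, each of which is one Merge, with \emph{repairs}, which shorten the long faces.

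\subsection{Live Cells}

\paragraph{Reserved edges.} In each cell choose a spanning tree that extends a spanning tree of its core. For each adjacent pair $x,y$ choose one edge between $Y_x$ and $Y_y$, called a \emph{link}. Tree edges and links are \emph{reserved}. All other edges with an end in $K$ are \emph{free}.

As the sweep proceeds, some cells are marked as \emph{spent}, and they stay so. Initially none is. Every Split will follow a path of reserved edges through unspent cells, and these cells will then be marked as spent. Copies of a vertex are regarded as belonging to its cell. No reserved edge is deleted before the final step. Therefore the trees of unspent cells, and the links between them, remain intact. Moreover, the paths used by different Splits are vertex-disjoint.

\paragraph{Routes.} For $x,y\in\{0,1\}^d$, the \emph{route} from $x$ to $y$ is the sequence of cells with indices
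\[
(y_1,\dots,y_i,x_{i+1},\dots,x_d),\qquad i=0,\dots,d.
\]
Consecutive indices are equal or adjacent. A route is \emph{open} if it contains no spent cell. The cell $C_x$ is \emph{live} if more than half of the $2^d$ routes from $x$ are open. A live cell is unspent, and a cell that is not live never becomes live again.

\begin{lemma}\label{lem:live}
\begin{itemize}
\item[\rm(i)] If $u$ cells are spent, then at most $2(d+1)u$ cells are not live.
\item[\rm(ii)] Any two vertices in live cells are joined by a simple path of reserved edges that lies in at most $2d+1$ unspent cells. This path has at most $\Lambda/20$ edges.
\end{itemize}
\end{lemma}
\begin{proof}
(i) For a fixed $i$, a given cell is the $i$-th term of exactly $2^d$ routes. So at most $(d+1)2^du$ routes are not open. Each cell that is not live is the origin of at least $2^{d-1}$ of them.

(ii) If $C_x$ and $C_{x'}$ are live, then the routes from $x$ and from $x'$ to some common $y$ are both open. Together they contain at most $2d+1$ cells. The trees of these cells and the links between them form a connected graph. It has at most $(2d+1)M\le\Lambda/20$ vertices by~\eqref{eq:large}.
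\end{proof}

A corner is \emph{live} if its vertex is in a live cell. A face is \emph{active} if it has a live corner. A free edge is \emph{eligible} if it is still present and has an end in a live cell. Both sides of an eligible edge lie on active faces, since each side is followed or preceded by a corner at that end.

\subsection{Repairs}

\begin{lemma}\label{lem:repair}
Let $F$ be an active face of length $\ell>\Lambda$. Using at most one Split and spending at most $2d+1$ cells, we can replace $F$ by at most two faces of length at most $\ell+\Lambda/20$, such that the active ones have length at most $4\ell/5$.
\end{lemma}
\begin{proof}
If $F$ has only one live corner, mark the cell of that corner as spent. Then $F$ is no longer active.

Otherwise the live corners divide $F$ into at least two arcs. We choose two live corners $p,q$ as described below, and join their vertices by the path $P$ of Lemma~\ref{lem:live}. We apply $\Split_{p,q,P}$ and mark the cells met by $P$ as spent. The new faces are given by Lemma~\ref{lem:split}.
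\begin{itemize}
\item If some arc has length at least $\ell/2$, let $p,q$ be its endpoints. The new face containing this arc has no live corner, and its length is at most $\ell+\Lambda/20$. The other new face has length at most $\ell/2+\Lambda/20$.
\item If all arcs are shorter than $\ell/2$, let $p$ be any live corner. Going around $F$ from $p$, we meet a live corner $q$ at a distance between $\ell/4$ and $3\ell/4$. Both new faces have length at most $3\ell/4+\Lambda/20$.
\end{itemize}
Since $\Lambda<\ell$, we have $3\ell/4+\Lambda/20\le4\ell/5$.
\end{proof}

\subsection{Rounds}

The faces with a corner in $K$ initially have total length at most $27|K|$. Deletions decrease this total. Splits increase it by at most $2|K|$ altogether, because their paths are vertex-disjoint. So the active faces always have total length at most $29|K|$. Put
\[
N=30|K|/\Lambda .
\]

\begin{lemma}\label{lem:round}
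Suppose that all active faces have length at most $\Lambda$. Then one Merge followed by at most $400$ repairs removes at least a fraction $1/N^2$ of the eligible edges, and again leaves all active faces with length at most $\Lambda$. Every face created has length at most $5\Lambda$.
\end{lemma}
\begin{proof}
Pack the active faces greedily into groups, closing a group as soon as its total length exceeds $\Lambda$. Every group has total length at most $2\Lambda$, and there are at most $29|K|/\Lambda+1\le N$ groups.

Form the multigraph with one node per group, in which each eligible edge joins the groups containing its two sides. It plays the role of the multinerve of this cover of the current level set. There are at most $N^2$ unordered pairs of nodes, repetitions allowed. So some pair carries a bundle $E$ containing at least a fraction $1/N^2$ of the eligible edges. Apply $\Merge_E$. By Lemma~\ref{lem:merge}, at every stage the faces replacing these two groups have total length at most $4\Lambda$.

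At most three of the resulting faces are longer than $\Lambda$. Apply Lemma~\ref{lem:repair} as long as some active face is longer than $\Lambda$. Since $4(4/5)^7<1$, each of these faces and its descendants need at most $2^7-1$ repairs. Every repaired face has length at most $4\Lambda$, so every face created has length at most $4\Lambda+\Lambda/20$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:part}]
Initially the active faces have length at most $3$, and there are at most $9|K|$ eligible edges. Repeat Lemma~\ref{lem:round} until no edge is eligible. No edge ever becomes eligible, so this takes at most $1+N^2\log(9n)$ rounds.

The number of spent cells is then $O(dN^2\log n)=O(N^2\log^2n)$. By Lemma~\ref{lem:live}, only $O(N^2\log^3n)$ cells are not live. The number $D$ of original vertices in these cells therefore satisfies
\[
D=O(MN^2\log^3n)=O\Big(\frac{|K|^2\log^6n}{\e^2\Lambda^2}\Big).
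\]

In a live cell, a vertex outside the core is now incident only to tree edges of that cell. As the final step, delete the tree edges that are not inside the core, working from the leaves inwards, in every live cell. Each of them has an end of degree $1$ when it is deleted. Its deletion shortens one face and creates an isolated vertex, so (ii) still holds. All our operations affect only faces with a corner in $K$ and edges with an end in $K$, which gives (i).

It remains to count the surviving edges with an end in $K$ or at a copy of a vertex of $K$. The links and the tree edges inside cores number at most $2^d(d+b)\le4\e|K|$. Every other such edge has an end in a cell that is not live. At most $9D$ original edges have this property, and the Splits have added at most $D$ more. This proves (iii).
\end{proof}

\section{Upper Bounds}

\subsection{Width of Ribbon Graphs}

\begin{theorem}\label{th:width}
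Let $G$ be a ribbon graph with $n\ge2$ vertices, degrees at most $9$ and faces of length at most $3$. Then $w(G)=O(n^{4/5}\log^{8/5}n)$.
\end{theorem}
\begin{proof}
Deleting all edges shows that $w(G)\le9n$, so we may assume~\eqref{eq:large}. Take the partition of Theorem~\ref{th:structure}. The vertices on a face of length at most $3$ are pairwise equal or adjacent. Hence no face has corners in two different parts $K_i$.

Treat the parts one after the other.
\begin{itemize}
\item If $|K_i|\le\Lambda$, delete all edges with an end in $K_i$. Their sides lie on the faces with a corner in $K_i$, whose total length is at most $27\Lambda$. By Lemma~\ref{lem:merge}, no longer face is created.
\item If $|K_i|>\Lambda$, apply Proposition~\ref{prop:part}.
\end{itemize}
Neither operation changes the edges or faces of another part. So each part is still in its initial state when its turn comes.

At most $9|Z|/2=O(\Lambda)$ edges have both ends in $Z$. Since $\sum_i|K_i|\le n$, the number of other remaining edges is
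\[
O\Big(\e n+\frac{n^2\log^6n}{\e^2\Lambda^2}\Big)=O\Big(\e n+\frac{\log^4n}{\e^4}\Big)=O(\Lambda),
\]
where we used $\Lambda=\e n\log n$ and $\e^5=n^{-1}\log^3n$. The faces now have total length $O(\Lambda)$, and we finish by deleting all remaining edges. Every face in this sweep has length $O(\Lambda)$.
\end{proof}

\subsection{Hyperbolic and Triangulated Surfaces}

\begin{theorem}\label{th:bers}
There is an absolute constant $c$ such that every closed hyperbolic surface of genus $g\ge2$ has a pants decomposition by geodesics of length at most $c\,g^{4/5}\log^{8/5}g$.
\end{theorem}
\begin{proof}
Let $S$ be the surface. Take $G\subset S$ from Theorem~\ref{th:trigons}, and $G'$ from Lemma~\ref{lem:degree}. The graph $G'$ has $O(g)$ vertices, so $w(G')=O(g^{4/5}\log^{8/5}g)$ by Theorem~\ref{th:width}.

Take the complete family of $\Sigma(G')$ given by Proposition~\ref{prop:pants}, and add the boundary circles of $\Sigma(G)$. The result is a complete family of $S$, because $S\setminus\Sigma(G)$ and $\Sigma(G)\setminus\Sigma(G')$ consist of discs and annuli. Each of its curves is freely homotopic to a closed walk in $G$ with at most $\max\{3,w(G')\}$ edges, and these edges have length $O(1)$. By Lemma~\ref{lem:complete}, the family contains a pants decomposition. Replace its curves by geodesics.
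\end{proof}

In particular, the total length of the decomposition is $O(g^{9/5}\log^{8/5}g)$, whereas the linear bounds give $O(g^2)$. Taking for $G$ the $1$-skeleton of a triangulation, the same proof yields a discrete version.

\begin{corollary}\label{cor:discrete}
A closed oriented surface of genus at least $2$, glued from $t$ triangles, has a pants decomposition in which every curve is freely homotopic to a closed walk with $O(t^{4/5}\log^{8/5}t)$ edges.
\end{corollary}

This improves on the bound $O(\sqrt{gt})$ of~\cite{CHM} whenever $g\ge t^{3/5+\delta}$ for a fixed $\delta>0$.

\section{Conclusion}

We have shown that the Bers constant grows at most like $g^{4/5}$, up to logarithmic factors. Two covers were used. A cover of the current level set let us pass the saddles in large bundles, so that few repairs were needed. A cover of the graph by cells let us keep a hypercube from its nerve, which supplied the shortcuts for these repairs.

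Two questions remain:
\begin{itemize}
\item The first is Buser's conjecture. Ignoring logarithms, our sweep makes $(n/\Lambda)^2$ repairs, which stays below $n$ as long as $\Lambda>\sqrt n$. The exponent $4/5$ arises because the separator, the cores and the cells that are not live are deleted at the end without further processing. Their faces are long, so our argument cannot simply be applied to them again. Can it be made recursive?
\item The second is algorithmic. The cutting step in Lemma~\ref{lem:step} asks for a sparse cut, and we have not addressed how to find one. Can a decomposition with the bound of Corollary~\ref{cor:discrete} be computed in near-linear time?
\end{itemize}

\appendix
\section{Proof of Lemma~\ref{lem:degree}}\label{app:degree}

Inside the disc of a vertex of degree $k$, replace the vertex by a small cycle of length $k$, with one new vertex on each incident edge end. This creates $2m$ vertices of degree $3$. If $k>3$, triangulate the interior of the cycle by a zigzag of diagonals, so that each vertex meets at most two of them.

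An old face of length $j\le3$ is now bordered by a closed walk of $2j$ edges, alternately new and old. Divide this walk into $j$ consecutive pairs, each consisting of a new edge followed by an old one. Next to each pair, inside $\Sigma(G)$, draw an edge that cuts off a triangle. These $j$ edges form a face of length $j$, parallel to the old boundary circle.

Let $G'$ be the resulting graph. All its faces have length at most $3$. Each of them bounds a disc in $\Sigma(G)$ or is parallel to a boundary circle, which gives (i). Each vertex has two corners on the former faces, and each of these corners receives at most two of the last edges drawn. Its degree is therefore at most $3+2+4=9$.

Finally, collapse each small cycle, with its interior, to the original vertex. Cycle edges and zigzag diagonals become points. Every other edge of $G'$ becomes a path homotopic, relative to its endpoints, to a single edge of $G$. This gives (ii). \qed

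\end{document}
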